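\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lemm}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\textnormal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}

\begin{document}

\title[Collision of temperature patches]
{Finite time collision of temperature patches for a Boussinesq-Navier-Stokes system with supercritical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

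\begin{abstract}
We consider the two-dimensional Boussinesq system with viscosity $|\DD|^\alpha$ and no heat diffusion. For $\frac34<\alpha<1$ we construct two disjoint temperature patches with $C^{1,\sigma}$ boundaries which, released from rest, touch in finite time. There is neither a force nor a wall, and the boundaries stay uniformly $C^{1,\sigma'}$ up to the contact. No such collision can occur when $\alpha=1$. We also determine the optimal order of tangency at the contact point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with singularity formation for the system
\begin{equation}\label{ns}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v+|\DD|^\alpha v+\nabla\pi=\theta e_2\\
\partial_t\theta+v\cdot\nabla\theta=0\\
\dive v=0\\
v_{|t=0}=v^0,\quad\theta_{|t=0}=\theta^0
\end{array}\right.
\end{equation}
on the torus $\TT^2=(\RR/2\pi\ZZ)^2$, whose points we write $(x,y)$. Here $v$ is the velocity, $\theta$ the temperature, $e_2=(0,1)$, and $|\DD|^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$.

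In the plane, Hmidi, Keraani and Rousset \cite{HKR} proved that \eqref{ns} is globally well-posed for $\alpha=1$. Their theorem is one endpoint of the critical line $\alpha+\beta=1$ for the systems with an additional heat diffusion $|\DD|^\beta$. That line has been studied by many authors since \cite{JMWZ}, and we refer to \cite{LWXY} for recent progress. In the opposite direction, the inviscid system is now known to blow up from smooth data, see \cite{SWZ} and the work of Chen, Hou and Xiang described there. It is natural to ask whether $\alpha=1$ is a true threshold for \eqref{ns}, or only the limit of a method.

We answer this question for temperature patches, that is, for piecewise constant temperatures. The boundary of a patch keeps its regularity for all time when $\alpha=2$ \cite{GG} and when $1<\alpha<2$ \cite{KX,LXY}. For $\alpha=1$ the a priori estimates in Section 6 of \cite{HKR}, which only require $\theta^0\in L^2\cap L^\infty$ as long as one stops at log-Lipschitz velocities, prevent distinct particles from ever meeting. We show that this breaks down as soon as $\alpha<1$.

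Our patches are a cold band lying above a hot band. Given even functions $h,g$ on $\TT$, we set, for $|y|\le\pi$,
\begin{equation}\label{bands}
\Theta[h,g](x,y)=\mathbf 1_{\{-g(x)<y<-h(x)\}}-\mathbf 1_{\{h(x)<y<g(x)\}}.
\end{equation}
We call a vector field \emph{symmetric} if its first component is odd in $x$ and even in $y$, and its second component is even in $x$ and odd in $y$.

\begin{defi}\label{def}
A \emph{patch solution} on $[0,T]$ is a distributional solution of \eqref{ns} with $v^0=0$ such that:
\begin{itemize}
\item $v$ is continuous on $[0,T]\times\TT^2$, symmetric, and belongs to $L^\infty_TC^\mu$, where $\mu=\alpha$ if $\alpha<1$, and $\mu$ is some number in $]\frac12,1[$ if $\alpha=1$;
\item $\theta(t)=\Theta[h(t),g(t)]$, where $h,g$ are even in $x$, continuous on $[0,T]\times\TT$ and of class $C^1$ on $[0,T[\times\TT$;
\item $0<h\le\frac18$ and $|g-\frac\pi2|\le\frac18$ for $t<T$.
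\end{itemize}
\end{defi}

The following theorem is our main result.

\begin{Theo}\label{theo1}
Let $\frac34<\alpha<1$, $\sigma=3\alpha-2$ and
$$
\frac{3-\alpha}2<q<\frac2{1+\alpha}\cdot
$$
There exist $\varepsilon,\sigma',T_0>0$ such that, for every $T\in]0,T_0]$, the system \eqref{ns} has a patch solution on $[0,T]$ with the following properties.
\begin{enumerate}
\item The interfaces are regular before the collision:
$$
h\in L^\infty_{\rm loc}([0,T[;C^{1,\sigma}),\qquad g\in L^\infty([0,T];C^{1,\sigma}).
$$
Moreover $h\in L^\infty([0,T];C^{1,\sigma'})$.
\item At time $T$ the two patches touch, at the origin only. More precisely,
$$
h(T,x)=\varepsilon|x|^q\quad\hbox{for }|x|\le\tfrac12,\qquad
\lim_{t\to T}\frac{h(t,0)}{(T-t)^{\frac q{2-(1+\alpha)q}}}\in\,]0,+\infty[.
$$
\end{enumerate}
\end{Theo}

The upper bounds on $\alpha$ and on $q$ are both optimal. Below, $\eta_0>0$ is a constant depending only on $\alpha$, which is fixed in Section \ref{sectionContour}. The solutions of Theorem \ref{theo1} satisfy $|\partial_xh|\le\eta_0$.

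\begin{Theo}\label{theo2}
{\rm(1)} If $\alpha=1$, every patch solution on $[0,T]$ satisfies $\min h(T,\cdot)>0$.

{\rm(2)} If $\frac34<\alpha<1$, no patch solution with $|\partial_xh|\le\eta_0$ can satisfy a bound $h(T,x)\le C|x|^{\frac2{1+\alpha}}$ near $x=0$.
\end{Theo}

Let us comment on these statements.

\begin{Rema}
The singularity is a splash: the arc-chord condition fails while each interface stays in $C^{1,\sigma'}$. Splashes occur for water waves \cite{CCFGG}, where the two fluid regions are separated by a vacuum. Here the gap is filled with fluid, which has to be expelled in finite time. For the Muskat problem and for generalized SQG patches, splashes are excluded under suitable regularity assumptions in \cite{GS,KL,JZ}, and the singularity of \cite{KRYZ} takes place on a wall. We know of no earlier construction of a patch collision for \eqref{ns}, or for its inertialess version studied in \cite{Cobb}.
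\end{Rema}

\begin{Rema}
We state the limits of the result. The temperature is discontinuous, and we do \emph{not} settle whether solutions of \eqref{ns} with $C^\infty$ data can blow up when $\alpha<1$. The colliding interfaces are in the Rayleigh-Taylor unstable position. The initial shape $h(0,\cdot)$ is produced by the proof, and we claim neither uniqueness nor stability of the solution, nor regularity of the interfaces beyond $C^{1,\sigma}$. The restriction $\alpha>\frac34$ comes from our treatment of inertia.
\end{Rema}

We now describe the proof. Let $\PP$ be the Leray projector and let
$$
\cK\theta=|\DD|^{-\alpha}\PP(\theta e_2)
$$
be the Stokes velocity. Following the diagonalization of \cite{HKR}, in the form used for $\alpha<1$ in \cite{JMWZ}, we write $v=\cK\theta+w$. The remainder $w$ is driven by a commutator and belongs to $C^{1,\sigma}$ as soon as $\theta$ is bounded. Thus it cannot cause a collision, and it cannot prevent one.

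The part $\cK\theta$ gives a nonlocal contour equation. When the gap is thin, the two interfaces nearly cancel each other's effect. In the reversed time $\tau=T-t$, what is left is the porous medium equation
\begin{equation}\label{pme}
\partial_\tau h=c_*\,\partial_x\big(h^{1+\alpha}\partial_xh\big).
\end{equation}
For \eqref{pme}, a zero of the form $|x|^q$ is filled instantaneously exactly when $q<\frac2{1+\alpha}$. On the other hand, a $C^1$ interface with small slope requires $q>1$. These two conditions are compatible if and only if $\alpha<1$.

Three difficulties have to be overcome to turn this into a proof. First, the contour equation has no comparison principle. We show that the defect is $O(h)$, which allows us to trap $h$ between two solutions of \eqref{pme} whose ratio tends to $1$ at the collision. Second, the comparison needs a small slope. We recover it from the flatness given by the barriers, through a maximum principle for the increments of $\partial_xh$ at the scale of the gap. Third, viscosity makes \eqref{ns} irreversible. We therefore solve for $h$ backward in time and for $g$ and $w$ forward in time, and we close the loop with Schauder's theorem.

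Some of the tools have antecedents. Singular solutions of unstable interface problems were obtained by reversing time in \cite{SCH}, and two-point boundary value problems in time are central to the recent inviscid constructions, see \cite{SWZ}. The estimate of the slope is in the spirit of the moduli of continuity of \cite{KNV,Cam} and of the nonlinear lower bounds of \cite{CV}.

The paper is arranged as follows. Section \ref{prelim} fixes the notation and derives the contour equations. Section \ref{sectionComm} contains the estimate of $w$. In Section \ref{sectionContour} we study the contour operator, and in Section \ref{sectionApriori} we derive the a priori estimates for the interfaces. Theorems \ref{theo1} and \ref{theo2} are proved in Sections \ref{proof1} and \ref{proof2}. The facts that we need about \eqref{pme} are gathered in the appendix.

\section{Notations and preliminaries}\label{prelim}

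\subsection{Notations}
We set $\delta=1-\alpha$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when both $A\lesssim B$ and $B\lesssim A$ hold. Constants may always depend on $\alpha$ and $q$; other dependences are indicated. Functions on $\TT$ are identified with periodic functions on $\RR$.

We fix an even function $\chi\in C_c^\infty(]-1,1[)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

Under the assumptions of Theorem \ref{theo1} we have
\begin{equation}\label{exponents}
\delta<\sigma<1,\qquad q>1,\qquad q\sigma<1,\qquad 2q+\alpha>3 .
\end{equation}
The first inequality is the condition $\alpha>\frac34$. The third follows from $2(3\alpha-2)<1+\alpha$.

\subsection{Functional spaces}
We denote by $(\Delta_j)_{j\ge-1}$ a dyadic decomposition of the functions on $\TT^2$ with zero mean, the symbol of $\Delta_j$ being supported in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. For non-integer $\mu>0$ the H\"older norm $\|f\|_{C^\mu}$ of such a function is equivalent to $\sup_j2^{j\mu}\|\Delta_jf\|_{L^\infty}$. In particular $\cK$ maps $L^\infty$ into $C^\alpha$ when $\alpha<1$. Symmetric vector fields have zero mean.

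\subsection{The contour equations}
Here $\alpha<1$. Let $G(s,r)=(s^2+r^2)^{\alpha/2}$. The symbol of $\cK$ is $|\xi|^{-2-\alpha}(-\xi_1\xi_2,\xi_1^2)$, and on $\RR^2$ the kernel of $|\DD|^{-2-\alpha}$ is $-c_\alpha G$ with $c_\alpha>0$. Hence the kernel of $\cK$ on $\RR^2$ is the even, locally integrable function
$$
S=c_\alpha\big(-G_{sr},\,G_{ss}\big)=|s|^{\alpha-2}\big(k_1(r/s),\,-k_0(r/s)\big),
$$
where
$$
k_0(m)=\alpha c_\alpha(\delta-m^2)(1+m^2)^{\frac\alpha2-2},\qquad
k_1(m)=\alpha(2-\alpha)c_\alpha\,m(1+m^2)^{\frac\alpha2-2}.
$$
By the Poisson summation formula, the kernel of $\cK$ on $\TT^2$ is the sum of $\chi(s)\chi(r)S(s,r)$ and a smooth periodic function. We denote by $Z$ the convolution with this smooth function. It maps $L^1$ into every $C^k$. If $\theta$ is even in $x$ and odd in $y$, then $\cK\theta$ and $Z\theta$ are symmetric.

For a function $f$ on $\TT$ we put
$$
U[f](x,y)=\int_\RR\chi(s)\int_0^{f(x+s)-y}S(s,r)\,dr\,ds .
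$$
Let $\theta=\Theta[h,g]$ with $0<h\le\frac18$ and $|g-\frac\pi2|\le\frac18$. Within distance $1$ of the strip $|y|\le\frac14$ we have $\theta=1-\mathbf 1_{\{y>h\}}-\mathbf 1_{\{y>-h\}}$. Within distance $1$ of the strip $|y-\frac\pi2|\le\frac14$ we have $\theta=-1+\mathbf 1_{\{y>g\}}$. Since $S$ is even, we obtain, with a constant $b_0$,
\begin{equation}\label{split}
\cK\theta=\begin{cases}
Z\theta+U[h]+U[-h]&\hbox{for }|y|\le\frac14,\\
Z\theta+b_0e_2-U[g]&\hbox{for }|y-\frac\pi2|\le\frac14.
\end{cases}
\end{equation}
In the first strip, $U[h]+U[-h]$ is therefore symmetric and bounded in $C^\alpha$. Up to a constant, $U[-h]$ is there the convolution of $\chi\chi S$ with a bounded function which is constant in $\{y>0\}$. This gives
\begin{equation}\label{mirror}
|\nabla^kU[-h](x,y)|\lesssim y^{\alpha-k},\qquad k=1,2,\quad0<y\le\tfrac14 .
\end{equation}

Let $B(m,p)=\int_0^m(k_0+pk_1)$. For $f\in C^1(\TT)$ we write $p=f'(x)$ and
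$$
m=\frac{f(x+s)-f(x)}s,\qquad m^*=-\frac{f(x+s)+f(x)}s,
$$
and we define
\begin{align*}
\cN[f](x)&=\int\chi(s)\sgn(s)|s|^{\alpha-1}B(m,p)\,ds,\\
\cF[f](x)&=\int\chi(s)\sgn(s)|s|^{\alpha-1}\big(B(m,p)+B(m^*,p)\big)ds .
\end{align*}
These are the values at $(x,f(x))$ of $-U_2+pU_1$, for $U=U[f]$ and for $U=U[f]+U[-f]$ respectively. As $k_0$ and $k_1$ are integrable, both are $O(1+|p|)$.

The transport equation for $\Theta[h,g]$ is equivalent to the kinematic condition $\partial_tf=(v_2-v_1\partial_xf)(x,f)$ for $f=h$ and $f=g$. With $v=\cK\theta+w$, $W=w+Z\theta$ and $\tau=T-t$, it reads
\begin{align}
\partial_\tau h&=\cF[h]-W_2(x,h)+W_1(x,h)\,\partial_xh,\label{eqh}\\
\partial_tg&=\cN[g]+b_0+W_2(x,g)-W_1(x,g)\,\partial_xg.\label{eqg}
\end{align}

\section{Stokes velocity and commutators}\label{sectionComm}

If $(v,\theta)$ solves \eqref{ns} and $\theta$ has zero mean, then $w=v-\cK\theta$ satisfies, with $u=v$,
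\begin{equation}\label{eqw}
\partial_tw+\PP\dive(u\otimes w)+|\DD|^\alpha w=\cK\dive(u\theta)-\PP\dive(u\otimes\cK\theta).
\end{equation}
Here $\dive(u\otimes f)=u\cdot\nabla f$. We study \eqref{eqw} as a linear equation for $w$.

\begin{prop}\label{propw}
Let $\frac12<\mu\le\alpha\le1$ and $\mu<1$. Let $u,w\in L^\infty_TC^\mu$ be divergence-free, let $w$ have zero mean, and let $\|\theta\|_{L^\infty}\le1$. If \eqref{eqw} holds, then
$$
\|\Delta_jw(t)\|_{L^\infty}\le e^{-ct2^{j\alpha}}\|\Delta_jw(0)\|_{L^\infty}
+CN\,2^{j(1-2\mu)}\min(t,2^{-j\alpha}),
$$
where $N=\|u\|_{L^\infty_TC^\mu}(1+\|w\|_{L^\infty_TC^\mu})$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be a multiplier whose symbol is smooth away from the origin and homogeneous of degree $-b$, and let $\kappa_j$ be the kernel of $\Delta_j\mathcal T$ on $\RR^2$. As in \cite{CET}, the condition $\dive u=0$ gives
\begin{multline*}
\big(\Delta_j\mathcal T\dive(u\otimes f)-u\cdot\nabla\Delta_j\mathcal Tf\big)(z)\\
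=\int\sum_i\partial_i\kappa_j(z')\big(u_i(z-z')-u_i(z)\big)\big(f(z-z')-f(z)\big)dz'.
\end{multline*}
The right side is $O(2^{j(1-b-\mu)}\|u\|_{C^\mu}\|f\|_{L^\infty})$, and it is also $O(2^{j(1-b-2\mu)}\|u\|_{C^\mu}\|f\|_{C^\mu})$. We use the first bound for $(\mathcal T,f)=(\cK,\theta)$, and the second for $(\PP,\cK\theta)$ and $(\PP,w)$. The two terms $u\cdot\nabla\Delta_j\cK\theta$ cancel, and we are left with
$$
(\partial_t+u\cdot\nabla+|\DD|^\alpha)\Delta_jw=f_j,\qquad\|f_j\|_{L^\infty}\lesssim N2^{j(1-2\mu)}.
$$

We conclude with a localized maximum principle (compare \cite{WZ}). Let $f$ be a component of $\pm\Delta_jw$ such that $f(z)=\|f\|_{L^\infty}$. Choose a Schwartz function $\rho\ge0$ of integral one with spectrum in $\{|\xi|\le\frac14\}$, and let $\rho_j=2^{2j}\rho(2^j\cdot)$. Since $|z'|^{-2-\alpha}\gtrsim2^{j\alpha}\rho_j(z')$ and $\rho_j\star f=0$, we have
$$
|\DD|^\alpha f(z)=c\int\frac{f(z)-f(z-z')}{|z'|^{2+\alpha}}dz'\gtrsim2^{j\alpha}f(z).
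$$
The transport term vanishes at $z$. The function $t\mapsto\|f(t)\|_{L^\infty}$ is Lipschitz, and its derivative is at most $-c2^{j\alpha}\|f\|_{L^\infty}+\|f_j\|_{L^\infty}$ almost everywhere. Integrating gives the result.
\end{proof}

Assume now that $\frac34<\alpha<1$, $\mu=\alpha$ and $w(0)=-\cK\theta(0)$. Let $\gamma=\frac{2\alpha-1}\alpha\in]0,1[$. We have $2^{j(1-\alpha)}\min(t,2^{-j\alpha})\le t^\gamma$ and $2^{j(2\alpha-1)}e^{-ct2^{j\alpha}}\lesssim t^{-\gamma}$. Since $1+\sigma=3\alpha-1$, Proposition \ref{propw} yields
\begin{equation}\label{wbounds}
\|w(t)\|_{C^\alpha}\le C_0+CNt^\gamma,\qquad\|w(t)\|_{C^{1,\sigma}}\le C(t^{-\gamma}+N).
\end{equation}

\section{The contour operator}\label{sectionContour}

We fix $\eta_0\in]0,\frac18]$ with $\eta_0\le\frac12\sqrt\delta$, so small that
\begin{equation}\label{elliptic}
k_0(m)+pk_1(m)\ge c>0\qquad\hbox{for }|m|,|p|\le\eta_0 .
\end{equation}

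\subsection{Approximation by the porous medium equation}
In this subsection and the next one, $q$ is any number in $]\frac{3-\alpha}2,2]$. We say that an even function $H\in C^3(\TT)$ is \emph{$M$-admissible} if there is $r_0\in]0,1]$ such that, with $R(x)=r_0+|x|$,
$$
H\ge M^{-1}R^q,\qquad|H^{(k)}|\le MR^{q-k}\quad(0\le k\le3)\qquad\hbox{on }[-\pi,\pi].
$$
The constants in Lemmas \ref{lemPME} and \ref{lemComp} depend on $M$, but not on $r_0$.

\begin{lemm}\label{lemPME}
There is $c_*=c_*(\alpha)>0$ such that every $M$-admissible function satisfies
$$
\big|\cF[H]-c_*(H^{1+\alpha}H')'\big|\lesssim H .
$$
\end{lemm}

\begin{proof}
Fix $x\in[-\pi,\pi]$ and write $R=R(x)$, $y=H(x)$, $p=H'(x)$. If $R\ge\frac18$, then $y\gtrsim1$ and there is nothing to prove. Let $R<\frac18$. We shall use repeatedly that
\begin{equation}\label{basic}
|p|R\lesssim y,\qquad R^{3q+\alpha-3}\lesssim y,\qquad\int_0^2s^{2q+\alpha-4}ds<\infty .
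\end{equation}
Introduce
$$
\Gamma(s,y,y')=G(s,y+y')-G(s,y-y')=\int_0^y\int_{-y'}^{y'}G_{rr}(s,a+b)\,db\,da .
$$
As $|\partial_s^iG_{rr}|\lesssim|s|^{\alpha-2-i}$, we have for $i=0,1$
\begin{equation}\label{Gamma}
|\partial_s^i\Gamma|\lesssim yy'|s|^{\alpha-2-i},\quad
|\partial_s^i\Gamma_y|\lesssim y'|s|^{\alpha-2-i},\quad
|\partial_s^i\Gamma_{y'}|\lesssim y|s|^{\alpha-2-i},
\end{equation}
and the second derivatives of $\partial_s^i\Gamma$ in $(y,y')$ are $O(|s|^{\alpha-2-i})$.

$\bullet$ {\sl Integration by parts.} Let $U=(U[H]+U[-H])(x,y)$, let $y'=H(x+s)$, and put
$$
\Phi(s,y,y')=\Big(\int_0^{y'-y}+\int_0^{-y'-y}\Big)G(s,r)\,dr .
$$
Then $U_2=c_\alpha\int\chi\Phi_{ss}\,ds$ and $\Phi_{y'}=-\Gamma$, so that
$$
U_2=c_\alpha\int\chi\,\Gamma_s\,H'(x+s)\,ds-c_\alpha\int\chi'\Phi_s\,ds .
$$
The last integral is $O(y)$, because $\Phi$ vanishes for $y=0$. Next let $\Psi=G(s,y'-y)+G(s,y'+y)$. Then $U_1=-c_\alpha\int\chi\Psi_s\,ds$ and $\Psi_{y'}=\Gamma_y$, so that
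$$
U_1=c_\alpha\int\chi\,\Gamma_y\,H'(x+s)\,ds+c_\alpha\int\chi'\Psi\,ds .
$$
The last integral is $O(|x|)$, because $\chi'$ is odd and $|H(x+s)-H(x-s)|=|H(s+x)-H(s-x)|\lesssim|x|$. Therefore
$$
\cF[H](x)=c_\alpha\int\chi(s)\,(-\Gamma_s+p\Gamma_y)\big(s,y,H(x+s)\big)\,H'(x+s)\,ds+O(y).
$$

$\bullet$ {\sl The region $|s|\ge R/2$.} By \eqref{Gamma}, the term with $\Gamma_s$ is bounded by $y\int\chi|s|^{2q+\alpha-4}ds\lesssim y$. For the term with $\Gamma_y$, put $x'=x+s$. The part $|x'|\le4R$ is $O(|p|R^{2q+\alpha-2})=O(y)$. In the part $|x'|>4R$ we group $x'$ with $-x'$. Since $H$ is even, $H'$ is odd and $\chi\Gamma_y$ is even in $s$, this produces the difference of the values of $\chi\Gamma_y$ at $s=x'-x$ and $s=x'+x$. The contribution is at most $C|p||x|\int_0^2(x')^{2q+\alpha-4}dx'\lesssim y$.

$\bullet$ {\sl The region $|s|\le R/2$.} Here $\chi=1$. Keeping the first argument of $\Gamma$ fixed, we expand the dependence on $x+s$ by Taylor's formula:
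\begin{align*}
\Gamma_s\,H'(x+s)&=\Gamma^0_s\,p+s\big(\Gamma^0_s\,H''(x)+\Gamma^0_{sy'}\,p^2\big)+O(|s|^{\alpha-1}R^{3q-3}),\\
p\,\Gamma_y\,H'(x+s)&=\Gamma^0_y\,p^2+O(|s|^{\alpha-1}R^{3q-3}).
\end{align*}
The superscript $0$ means evaluation at $(s,y,y)$. The remainders contribute $O(R^{3q+\alpha-3})$. The term $\Gamma_s^0p$ is odd in $s$ and integrable, so it contributes nothing. By \eqref{Gamma}, the other terms can be integrated over the whole line at the cost of another error $O(R^{3q+\alpha-3})$. Integrating by parts, we find
$$
\cF[H](x)=c_\alpha H''(x)\int_\RR\Gamma^0ds+c_\alpha p^2\int_\RR(\Gamma^0_y+\Gamma^0_{y'})\,ds+O(y).
$$
Finally $\int\Gamma^0ds=c'y^{1+\alpha}$ with $c'=\int\big((s^2+4)^{\alpha/2}-|s|^\alpha\big)ds\in]0,\infty[$, and the second integral is the derivative of the first with respect to $y$. This proves the lemma with $c_*=c_\alpha c'$.
\end{proof}

\subsection{An approximate comparison principle}

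\begin{lemm}\label{lemComp}
Let $H$ be $M$-admissible. Let $f\in C^1(\TT)$ be even, with $|f'|\le\eta_0$ and $0<f\le MR^q$ on $[-\pi,\pi]$. If $f\le H$ and $f(x)=H(x)$, then
$$
\cF[f](x)\le\cF[H](x)+CH(x).
$$
If $f\ge H$ and $f(x)=H(x)$, then $\cF[f](x)\ge\cF[H](x)-CH(x)$.
\end{lemm}

\begin{proof}
We keep the notation $R,y,p$ of the previous proof, and note that $f'(x)=p$. We may assume that $R$ is smaller than a constant depending on $M$. In particular $|p|$ is small and $|H'|\le\eta_0$ on $[x-R,x+R]$. We have
$$
\cF[f](x)-\cF[H](x)=\int\int_{H(x+s)}^{f(x+s)}\big(J_0+pJ_1\big)(s,y')\,dy'\,ds,
$$
where
$$
J_i=\chi(s)|s|^{\alpha-2}\big(k_i(m)-k_i(m^*)\big),\qquad m=\frac{y'-y}s,\quad m^*=-\frac{y'+y}s .
$$
Observe that $(m^*)^2-m^2=4yy'/s^2$ and $|m+m^*|=2y/|s|$, and that the arguments $m$ and $m^*$ differ by $2y'/|s|$.

$\bullet$ {\sl Small $s$.} If $|s|\le R$ and $y'$ lies between $f(x+s)$ and $H(x+s)$, then $|m|\le\eta_0\le\frac12\sqrt\delta$. As a function of $m^2$, $k_0$ has a negative derivative on $[0,\delta]$ and is negative on $]\delta,\infty[$. Hence
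$$
k_0(m)-k_0(m^*)\gtrsim\min\Big(1,\frac{yy'}{s^2}\Big)\ge\min\Big(1,\frac y{|s|}\Big)\min\Big(1,\frac{y'}{|s|}\Big).
$$
On the other hand $|k_1(m)-k_1(m^*)|\lesssim\min(1,y'/|s|)$. Since $|p|$ is small and $|p|R\lesssim y$, there is $c_0=c_0(M)\in]0,1]$ such that $J_0+pJ_1\ge0$ for $|s|\le c_0R$. In both cases of the lemma, this region contributes with the favourable sign.

$\bullet$ {\sl Large $s$.} For $|s|\ge c_0R$ we have $0<y'\lesssim|s|^q$. The function $k_0$ is Lipschitz in $m^2$, and the functions $k_1(m)$ and $mk_1'(m)$ are Lipschitz in $m$. Thus
$$
|J_0|\lesssim yy'|s|^{\alpha-4},\qquad|J_1|\lesssim y'|s|^{\alpha-3},\qquad|\partial_sJ_1|\lesssim y'|s|^{\alpha-4}.
$$
By \eqref{basic}, $J_0$ contributes $O(y)$. Let $x'=x+s$. The contribution of $pJ_1$ on $|x'|\le4R$ is $O(|p|R^{2q+\alpha-2})=O(y)$. As $J_1$ is odd in $s$ while $f$ and $H$ are even, its contribution on $|x'|>4R$ equals
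$$
p\int_{4R}^\infty\int_{H(x')}^{f(x')}\big(J_1(x'-x,y')-J_1(x'+x,y')\big)dy'dx' .
$$
This is at most $C|p||x|\int_0^2(x')^{2q+\alpha-4}dx'\lesssim y$ in absolute value.
\end{proof}

\subsection{Increments of the slope}
From now on $q$ and $\sigma$ satisfy \eqref{exponents}. For smooth $f$ and $p=f'$, we have $\partial_xm=(p(x+s)-p(x))/s$, and differentiation gives
\begin{equation}\label{slope}
\partial_x\cN[f]=\cL p+b\,\partial_xp,
\end{equation}
where $b(x)=U_1[f](x,f(x))$ and
\begin{gather*}
\cL p(x)=\int\chi(s)\,k(x,s)\,\frac{p(x+s)-p(x)}{|s|^{1+\delta}}\,ds,\qquad k(x,s)=k_0(m)+p(x)k_1(m),\\
b'(x)=\int\chi(s)\,k_1(m)\,\frac{p(x+s)-p(x)}{|s|^{1+\delta}}\,ds .
\end{gather*}

\begin{lemm}\label{lemSlope}
Let $\ell:\TT\to]0,1]$ be smooth with $|\ell'|\le\frac12$. Suppose that $\omega=\ell^{-\sigma}$ satisfies
\begin{equation}\label{A1}
\frac1{|I|}\int_I\omega\le M_1\,\omega(x)\quad\hbox{for every interval }I\ni x .
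\end{equation}
Let $f$ be smooth, with $|p|\le\eta\le\eta_0$ and
$$
|p(z+d)-p(z)|\le\omega(z)|d|^\sigma\qquad\hbox{for all }z,d\in\RR .
$$
Then $|b'|\le C\ell^{-\delta}$. If moreover $p(x+d)-p(x)=\pm\omega(x)|d|^\sigma$ for some $x$ and some $d\ne0$, then $|d|\le\ell(x)$ and
$$
\pm\frac{\cL p(x+d)-\cL p(x)}{|d|^\sigma}\le(C-c\,\eta^{-\delta})\,\ell(x)^{-\delta}\omega(x).
$$
The constants $c,C>0$ depend only on $\alpha$ and $M_1$.
\end{lemm}

\begin{proof}
Since $\sigma>\delta$,
\begin{equation}\label{int}
\int\frac{|p(z+s)-p(z)|}{|s|^{1+\delta}}ds\le\int\frac{\min\big(1,(|s|/\ell(z))^\sigma\big)}{|s|^{1+\delta}}ds\lesssim\ell(z)^{-\delta},
\end{equation}
which gives the bound on $b'$.

Assume now that equality holds at $(x,d)$, and write $\ell=\ell(x)$. As $\omega(x)|d|^\sigma\le2\eta\le1$, we have $|d|\le\ell$, and so $\ell(x+d)\approx\ell$. Let
$$
\varphi(z)=\pm\frac{p(z+d)-p(z)}{|d|^\sigma}\cdot
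$$
Then $\varphi\le\omega$, with equality at $x$. The quantity to be estimated is $\mathrm I+\mathrm{II}-\mathrm{III}$, with
\begin{align*}
\mathrm I&=\pm\int\chi(s)\frac{k(x+d,s)-k(x,s)}{|d|^\sigma}\,\frac{p(x+d+s)-p(x+d)}{|s|^{1+\delta}}ds,\\
\mathrm{II}&=\int\chi(s)k(x,s)\frac{\omega(x+s)-\omega(x)}{|s|^{1+\delta}}ds,\\
\mathrm{III}&=\int\chi(s)k(x,s)\frac{(\omega-\varphi)(x+s)}{|s|^{1+\delta}}ds .
\end{align*}

$\bullet$ {\sl Estimation of $\mathrm I$.} The quotient $m$ is the average of $p$ over the interval with endpoints $x$ and $x+s$. Hence \eqref{A1} gives $|k(x+d,s)-k(x,s)|\lesssim\omega(x)|d|^\sigma$. By \eqref{int}, $|\mathrm I|\lesssim\ell^{-\delta}\omega(x)$.

$\bullet$ {\sl Estimation of $\mathrm{II}$.} For $|s|\le\ell$ we use $|\omega(x+s)-\omega(x)|\lesssim\omega(x)|s|/\ell$. For $|s|>\ell$ we decompose dyadically and use \eqref{A1}. This gives $|\mathrm{II}|\lesssim\ell^{-\delta}\omega(x)$.

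$\bullet$ {\sl Estimation of $\mathrm{III}$.} The integrand is nonnegative by \eqref{elliptic}. Let $I=[x-4\eta\ell,x+4\eta\ell]$. The integral of $p(\cdot+d)-p$ over any interval is at most $2\eta|d|$ in absolute value, so that
$$
\int_I\varphi\le2\eta|d|^{1-\sigma}\le2\eta\,\ell\,\omega(x).
$$
On the other hand $\omega\ge\frac12\omega(x)$ on $I$, whence $\int_I\omega\ge4\eta\,\ell\,\omega(x)$. Consequently
$$
\mathrm{III}\gtrsim(\eta\ell)^{-1-\delta}\int_I(\omega-\varphi)\gtrsim\eta^{-\delta}\ell^{-\delta}\omega(x).\qedhere
$$
\end{proof}

\section{A priori estimates for the interfaces}\label{sectionApriori}

Let $\alpha$ and $q$ be as in Theorem \ref{theo1}, and let $a=1/(2-(1+\alpha)q)>0$. We denote by $\bar H$ the solution of \eqref{pme} on $\RR$ with initial value $|x|^q$, which is described in the appendix. For $0<\varepsilon\le1$, $0\le\tau\le1$ and $|x|\le\pi$ we set
$$
H(\tau,x)=\varepsilon\Big(\chi(x)\bar H(\varepsilon^{1+\alpha}\tau,x)+1-\chi(x)\Big),\qquad
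R(\tau,x)=(\varepsilon^{1+\alpha}\tau)^a+|x| .
$$
Lemma \ref{lemProfile} gives the following bounds, with constants \emph{independent of $\varepsilon$}:
\begin{gather}
H\approx\varepsilon R^q,\qquad|\partial_x^kH|\lesssim HR^{-k}\quad(k\le3),\label{H1}\\
|\partial_\tau H|\lesssim H\min(\tau^{-1},H^{-\delta}),\qquad
\big|\partial_\tau H-c_*\partial_x(H^{1+\alpha}\partial_xH)\big|\lesssim H.\label{H2}
\end{gather}
For the first bound in \eqref{H2} we used $|\partial_\tau H|/H\lesssim\varepsilon^{1+\alpha}R^{-1/a}\approx H^{1+\alpha}R^{-2}$ and $H\lesssim R$. The second holds because the error is supported in $\frac12\le|x|\le1$. Since $q\sigma<1$, the weight $H(\tau,\cdot)^{-\sigma}$ satisfies \eqref{A1} with a constant $M_1$ independent of $\varepsilon$ and $\tau$.

We regularize \eqref{eqh} and \eqref{eqg} by a small viscosity, and we regard $W$ as given. Let $W$ be a symmetric vector field which is continuous in time with values in every $C^k(\TT^2)$. We assume that
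$$
\|W(\tau)\|_{C^{1,\sigma}}\le K(\tau),
$$
where $K\ge1$ is continuous on $[0,T]$, and we put $\Lambda(\tau)=\int_0^\tau K$. For $\tau_0>0$ and $\nu=(\varepsilon^{1+\alpha}\tau_0)^{2a}$ we consider
\begin{equation}\label{reg}
\left\{\begin{array}{l}
\partial_\tau h=\nu\partial_x^2h+\cF[h]-W_2(x,h)+W_1(x,h)\partial_xh,\qquad h(0)=H(\tau_0),\\[2pt]
\partial_\tau g=\nu\partial_x^2g+\cN[g]+b_0+W_2(x,g)-W_1(x,g)\partial_xg,\qquad g(0)=\frac\pi2 .
\end{array}\right.
\end{equation}
The two problems are uncoupled. In Section \ref{proof1} they will be solved in opposite directions of time.

These equations are semilinear and parabolic. Indeed $m$ is an average of translates of $\partial_xf$ and $\chi(s)|s|^{\alpha-1}$ is integrable. Hence $\cN$ is Lipschitz on bounded sets from $C^{k+1,\lambda}$ to $C^{k,\lambda}$, for $k\ge0$ and $0\le\lambda<1$. The same is true of $\cF-\cN$ on functions with a positive lower bound, since $U[-h]$ is smooth in $\{y>0\}$. Thus \eqref{reg} has a unique local solution. It is even, smooth in $x$, $C^1$ in time, and depends continuously on $W$. It persists as long as $h$ and $g$ stay bounded in $C^1$ and $h$ stays in a compact subset of $]0,\frac14[$.

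\begin{prop}\label{apriori}
There exist $\varepsilon,\Lambda_0,C>0$, depending only on $\alpha$ and $q$, with the following property. If $\tau_0\le\Lambda_0$ and $\Lambda(T)\le\Lambda_0$, the solution of \eqref{reg} exists on $[0,T]$. It satisfies $0<h\le\frac18$, $|g-\frac\pi2|\le\frac18$, $|\partial_xh|\le\eta_0$, $\|g\|_{C^{1,\sigma}}\le C$ and, with $\tilde H=H(\tau+\tau_0,x)$,
\begin{gather}
|h-\tilde H|\le C\big(\tau_0+\Lambda(\tau)\big)\tilde H,\label{close}\\
|\partial_xh(\tau,x+d)-\partial_xh(\tau,x)|\le2\big(|d|/\tilde H\big)^\sigma\qquad\hbox{for all }x,d.\label{holder}
\end{gather}
\end{prop}

\begin{proof}
We shall choose four constants, in this order: $\eta\le\eta_0$ small, $\varepsilon$ small, $A$ large, and $\Lambda_0$ small. We require $\varepsilon$ to be so small that $|\partial_xH|\le\eta/4$ and $H\le1/32$, and we require $(1+A)\Lambda_0\le\frac1{10}$. Note that $T\le\Lambda(T)\le\Lambda_0$. Define
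$$
\lambda_\pm=e^{\pm(\tau_0+A\Lambda(\tau))},\qquad
\tau_\pm=\tau_0+\int_0^\tau\lambda_\pm^{1+\alpha},\qquad
H^\pm=\lambda_\pm H(\tau_\pm,x),
$$
and
$$
\ell=e^{-A\Lambda(\tau)}\tilde H,\qquad\omega=\ell^{-\sigma},\qquad p=\partial_xh .
$$
We have $\tau_\pm/(\tau+\tau_0)=1+O(\tau_0+A\Lambda)$. Together with \eqref{H2}, this gives
\begin{equation}\label{pinch}
|H^\pm/\tilde H-1|\lesssim\tau_0+A\Lambda(\tau).
\end{equation}
We take $\Lambda_0$ small enough that $\frac12\tilde H\le H^\pm\le2\tilde H$.

We claim that the following strict inequalities hold on $[0,T]$:
\begin{equation}\label{boot}
H^-<h<H^+,\qquad|p|<\eta,\qquad|p(x+d)-p(x)|<\omega(x)|d|^\sigma\quad(d\ne0).
\end{equation}
The first two hold at $\tau=0$. The third is trivial for $|d|\ge\ell(x)$. For $|d|\le\ell(x)$ it follows at $\tau=0$ from $H|\partial_x^2H|\lesssim\varepsilon^2$. Since the solution is smooth in $x$, the inequalities \eqref{boot} define an open condition in time. It is thus enough to consider a time $\tau>0$ such that they hold on $[0,\tau[$, and to show that they are still strict at time $\tau$.

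$\bullet$ {\sl The barriers.} In this step constants may depend on $\varepsilon$, but not on $A$. The functions $H^\pm(\tau)$ are $M$-admissible with $M=M(\varepsilon)$. By \eqref{H2} and Lemma \ref{lemPME},
$$
\partial_\tau H^\pm=\pm AKH^\pm+\cF[H^\pm]+O(H^\pm).
$$
Suppose that $h=H^+$ at a point $x\in[-\pi,\pi]$. At this point $\partial_\tau h\ge\partial_\tau H^+$. The choice of $\nu$ gives $\nu\partial_x^2h\le\nu\partial_x^2H^+\lesssim H^+$. As $W_2$ is odd in $y$ and $W_1$ is odd in $x$,
\begin{equation}\label{Wsmall}
|W_2(x,h)|+|W_1(x,h)\,p|\lesssim K\big(h+|x||\partial_xH^+|\big)\lesssim KH^+ .
\end{equation}
Finally $\cF[h]\le\cF[H^+]+CH^+$ by Lemma \ref{lemComp}. Altogether $AK\le CK$, which is false for large $A$. Contact with $H^-$ is excluded in the same way.

$\bullet$ {\sl The size of the slope.} Let $\vartheta=(\eta/4)^{1/\sigma}$. By the third inequality in \eqref{boot}, $p(x)$ differs by at most $\eta/4$ from its average over $[x,x+\vartheta\ell(x)]$. We compute this average from the values of $h$ at the endpoints, and we use \eqref{pinch}. This gives
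$$
|p(x)|\le\frac\eta4+\|\partial_x\tilde H\|_{L^\infty}+\frac{C(1+A)\Lambda_0}\vartheta<\eta
$$
if $\Lambda_0$ is small.

$\bullet$ {\sl The increments of the slope.} In this step constants are independent of $\eta$, $\varepsilon$ and $A$. Let $V(x)=(U[-h]+W)(x,h(x))$. By \eqref{slope},
$$
\partial_\tau p=\nu\partial_x^2p+\cL p+\mathsf B\,\partial_xp+E,\qquad\mathsf B=b+V_1,\quad E=-V_2'+pV_1'.
$$
Since $h\approx\ell$, the bound \eqref{mirror} and Lemma \ref{lemSlope} give, for $|d|\le\ell(x)$,
\begin{equation}\label{BE}
|\mathsf B'|\lesssim\ell^{-\delta}+K,\qquad
|E(x+d)-E(x)|\lesssim(\ell^{-\delta}+K)\,\omega(x)|d|^\sigma .
\end{equation}
Moreover $\mathsf B$ is the value on the interface of the first component of $U[h]+U[-h]+W$. This component vanishes for $x=0$, so $|\mathsf B(x)|\lesssim|x|^\alpha+K|x|$ on $[-\pi,\pi]$. By \eqref{H1}, \eqref{H2} and $\ell\lesssim R$, we infer
\begin{equation}\label{weight}
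|\mathsf B\,\partial_x\omega|+\nu|\partial_x^2\omega|\lesssim(\ell^{-\delta}+K)\,\omega,\qquad
\partial_\tau\omega\ge(\sigma AK-C\ell^{-\delta})\,\omega .
\end{equation}

Suppose that $p(x+d)-p(x)=\pm\omega(x)|d|^\sigma$ for some $d\ne0$, and let $\varphi$ be the function introduced in the proof of Lemma \ref{lemSlope}. At the point $x$ we have
$$
\partial_\tau\varphi\ge\partial_\tau\omega,\qquad\partial_x\varphi=\partial_x\omega,\qquad\partial_x^2\varphi\le\partial_x^2\omega .
$$
Maximality with respect to $d$ gives $|\partial_xp(x+d)|=\sigma\omega(x)|d|^{\sigma-1}$. The equation for $p$ shows that
\begin{multline*}
\partial_\tau\varphi=\nu\partial_x^2\varphi+\mathsf B(x)\partial_x\varphi\pm\frac{\cL p(x+d)-\cL p(x)}{|d|^\sigma}\\
\pm\frac{(\mathsf B(x+d)-\mathsf B(x))\,\partial_xp(x+d)+E(x+d)-E(x)}{|d|^\sigma}\cdot
\end{multline*}
Using Lemma \ref{lemSlope}, \eqref{BE} and \eqref{weight}, and dividing by $\omega(x)$, we obtain
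$$
\sigma AK\le CK+(C-c\,\eta^{-\delta})\,\ell^{-\delta}.
$$
We fix $\eta$ so that $c\,\eta^{-\delta}\ge C$. The inequality is then false for large $A$.

This proves \eqref{boot}, and with it the existence of $h$ on $[0,T]$ and the bounds \eqref{close} and \eqref{holder}.

$\bullet$ {\sl The outer interface.} As long as $|\partial_xg|\le\eta$, the maximum principle gives $|g-\frac\pi2|\lesssim\Lambda(\tau)$. We repeat the last two steps with $\ell=e^{-A\Lambda(\tau)}$, with $\frac\pi2$ in place of $\tilde H$ in the second step, and with $V=-(W+b_0e_2)(x,g)$. The weight is now independent of $x$, so \eqref{BE} and \eqref{weight} are immediate. We obtain $|\partial_xg|<\eta$ and $|\partial_xg(x+d)-\partial_xg(x)|\le2|d|^\sigma$ on $[0,T]$.
\end{proof}

\section{Proof of Theorem \ref{theo1}}\label{proof1}

We first solve an approximate system by a fixed point argument. We then pass to the limit, and finally we describe the collision. The number $\varepsilon$ is the one given by Proposition \ref{apriori}.

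\subsection{The approximate system}
Let $J_n$ be the convolution with a nonnegative mollifier of radius $1/n$ which is even in each variable. Let $M_0=2C_0+1$, with $C_0$ as in \eqref{wbounds}, and let $M_0'$ be a constant to be chosen. We denote by $\mathcal C$ the set of pairs
$$
(\tilde w,\tilde\theta)\in C([0,T];C(\TT^2))\times C([0,T];L^2(\TT^2))
$$
such that $\tilde w$ is symmetric and divergence-free, $\tilde\theta$ is even in $x$ and odd in $y$, and
$$
|\tilde\theta|\le1,\qquad\|\tilde w(t)\|_{C^\alpha}\le M_0,\qquad\|\tilde w(t)\|_{C^{1,\sigma}}\le M_0'\,t^{-\gamma}.
$$
This set is nonempty, closed and convex.

Given $(\tilde w,\tilde\theta)\in\mathcal C$, let $W=J_n\tilde w+Z\tilde\theta$. For $T\le1$ we have
$$
\|W(t)\|_{C^{1,\sigma}}\le K_n(t):=C\min(t^{-\gamma},C_n),\qquad K_n\ge1,
$$
with $C$ independent of $n$. Since $\gamma<1$, we have $\int_0^TK_n\le\Lambda_0$ for all $n$ if $T$ is small. We take $n\ge1/\Lambda_0$ and $\tau_0=1/n$, and we apply Proposition \ref{apriori} twice:
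\begin{itemize}
\item to the equation for $h$, with $\tau=T-t$ and the field $W(T-\tau)$;
\item to the equation for $g$, with $\tau=t$ and the field $W(t)$.
\end{itemize}
We regard $h$ and $g$ as functions of $t$, and we put $\theta=\Theta[h,g]$. Finally, we let $w$ be the solution of the linear equation \eqref{eqw} with
$$
u=J_n(\cK\tilde\theta+\tilde w),\qquad J_n\theta\hbox{ in place of }\theta,\qquad w(0)=-\cK J_n\theta(0).
$$
The coefficients and the data are smooth in space. Hence the usual $H^k$ energy estimates give a unique solution, which is smooth in space, symmetric and divergence-free.

We have $\|u\|_{C^\alpha}\le C+M_0$. If $T$ is small, the first inequality in \eqref{wbounds} therefore gives $\|w(t)\|_{C^\alpha}\le M_0$. The second one then gives $\|w(t)\|_{C^{1,\sigma}}\le M_0't^{-\gamma}$, with $M_0'$ depending only on $M_0$. We fix this value of $M_0'$, and then $T_0$ so that all the smallness conditions above hold for $T\le T_0$. Then $(\tilde w,\tilde\theta)\mapsto(w,\theta)$ maps $\mathcal C$ into itself.

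For fixed $n$ this map is continuous, by continuous dependence for \eqref{reg} and \eqref{eqw}. Its range is relatively compact, because $h$, $g$ and $w$ are bounded in $C^1$, in time and space, by constants depending on $n$. By Schauder's theorem there is a fixed point. We denote it by $(w_n,\theta_n)$, its interfaces by $h_n,g_n$, and the corresponding viscosity by $\nu_n$.

\subsection{Passage to the limit}
By \eqref{split}, the functions $f=h_n$ and $f=g_n$ satisfy
\begin{equation}\label{kin}
\partial_tf=\mp\nu_n\partial_x^2f+\big(v_{n,2}-v_{n,1}\partial_xf\big)(x,f),\qquad v_n=\cK\theta_n+J_nw_n .
\end{equation}
They are uniformly Lipschitz in $x$, and $v_n$ is bounded in $L^\infty_TC^\alpha$. So $\partial_tf$ is bounded in $L^\infty_TW^{-1,\infty}$. Likewise $w_n$ is bounded in $L^\infty_TC^\alpha$ and, by \eqref{eqw}, $\partial_tw_n$ is bounded in $L^\infty_TH^{-1}$.

By Ascoli's theorem, along a subsequence, $h_n$, $g_n$ and $w_n$ converge uniformly to some $h$, $g$ and $w$. It follows that $\theta_n\to\theta=\Theta[h,g]$ in $C([0,T];L^2)$, and that $v_n\to v=\cK\theta+w$ uniformly. We have $v\in L^\infty_TC^\alpha$ and $v(0)=0$.

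For $t\ge T/2$ the functions $K_n$ are bounded uniformly in $n$. Hence, with $\tau=T-t$ and $H=H(\tau,x)$, the bounds \eqref{close} and \eqref{holder} become
\begin{equation}\label{limit}
|h-H|\le C_T\,\tau H,\qquad|\partial_xh(t,x+d)-\partial_xh(t,x)|\le2(|d|/H)^\sigma .
\end{equation}
We also keep $h\ge H/2$, $|\partial_xh|\le\eta_0$ and $\|g\|_{C^{1,\sigma}}\le C$. In particular $h>0$ for $t<T$, and $h$ is locally bounded in $C^{1,\sigma}$ on $[0,T[$. By interpolation, $\partial_xh$ and $\partial_xg$ are continuous on $[0,T[\times\TT$.

Since $\nu_n\to0$, we can pass to the limit in \eqref{kin}. Thus $h$ and $g$ are $C^1$ on $[0,T[\times\TT$ and satisfy the kinematic condition for the continuous, symmetric, divergence-free field $v$. This means that
$$
\partial_t\theta+\dive(v\theta)=0 .
$$
Passing to the limit in the equation for $w_n$, we obtain \eqref{eqw} with $u=v$. We add to it the identities $\partial_t\cK\theta=-\cK\dive(v\theta)$ and $|\DD|^\alpha\cK\theta=\PP(\theta e_2)$, and we find
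$$
\partial_tv+\PP\dive(v\otimes v)+|\DD|^\alpha v=\PP(\theta e_2).
$$
Hence $(v,\theta)$ is a patch solution on $[0,T]$.

\subsection{The collision}
By \eqref{limit} we have $h(T,\cdot)=H(0,\cdot)$. This function equals $\varepsilon|x|^q$ for $|x|\le\frac12$, and it is positive for $0<|x|\le\pi$. Moreover
$$
h(t,0)=(1+O(\tau))\,\varepsilon\,(\varepsilon^{1+\alpha}\tau)^{aq}\,\bar H(1,0).
$$
This proves part (2) of the theorem.

It remains to bound $h$ in $C^{1,\sigma'}$ up to time $T$. Let $e=h-H$. By \eqref{limit} and \eqref{H1},
$$
|e|\lesssim\tau H,\qquad|\partial_xe(x+d)-\partial_xe(x)|\lesssim(|d|/H)^\sigma .
$$
Averaging $\partial_xe$ over an interval of length $\tau^{1/(1+\sigma)}H$ gives $|\partial_xe|\lesssim\tau^{\sigma/(1+\sigma)}$. Since $H\gtrsim\tau^{aq}$, we conclude that
$$
|\partial_xe(x+d)-\partial_xe(x)|\lesssim\min\big(\tau^{\frac\sigma{1+\sigma}},\,|d|^\sigma\tau^{-aq\sigma}\big)\lesssim|d|^{\sigma''},
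$$
where $\sigma''=\sigma/(1+aq(1+\sigma))$. By \eqref{H1}, $\partial_xH$ is bounded in $C^{q-1}$. We may thus take $\sigma'=\min(\sigma'',q-1)$, and the proof is complete.\qed

\section{Proof of Theorem \ref{theo2}}\label{proof2}

\subsection{The critical case}
Let $\alpha=1$. We apply Proposition \ref{propw} to $w=v-\cK\theta$, with $u=v$. Since $w(0)=-\cK\theta^0$ and $2\mu>1$, we get $\|\Delta_jw(t)\|_{L^\infty}\lesssim2^{-j}$ uniformly on $[0,T]$. The same bound holds for $\cK\theta$. Hence $v$ is log-Lipschitz, uniformly in time.

Let $h_{\min}(t)=\min_xh(t,x)$. At a minimum point we have $\partial_xh=0$, so $\partial_th=v_2(x,h)$. As $v_2(x,0)=0$, it follows that $h_{\min}'\ge-Ch_{\min}\log(1/h_{\min})$ almost everywhere. Therefore $h_{\min}(T)\ge h_{\min}(0)^{\exp(CT)}>0$.

\subsection{The order of tangency}
Let $\frac34<\alpha<1$ and $q=\frac2{1+\alpha}$. This value of $q$ is allowed in Lemmas \ref{lemPME} and \ref{lemComp}. By \eqref{wbounds}, the field $W=v-\cK\theta+Z\theta$ is bounded in $C^1$ on $[T/2,T]$, and $h$ solves \eqref{eqh}.

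Suppose that $h(T,x)\le C|x|^q$ near $x=0$. For $0<r_0\le1$ consider
$$
H^\sharp(\tau,x)=\lambda_0e^{A\tau}\big(r_0^2+\sin^2(x/2)\big)^{q/2},\qquad0\le\tau\le\tau_1:=\min(1/A,T/2).
$$
We fix $\lambda_0$, independently of $r_0$, so that $h<H^\sharp$ at $\tau=0$. The functions $H^\sharp(\tau)$ are $M$-admissible, with $M$ independent of $r_0$ and $A$. Since $(2+\alpha)q-2=q$, Lemma \ref{lemPME} gives $|\cF[H^\sharp]|\lesssim H^\sharp$.

If $h$ touched $H^\sharp$ at a first time $\tau\in]0,\tau_1]$, then Lemma \ref{lemComp} and the bound \eqref{Wsmall} would give, at the contact point,
$$
AH^\sharp\le\partial_\tau h\le CH^\sharp,
$$
with $C$ independent of $r_0$ and $A$. We take $A>C$. Then $h<H^\sharp$ for $0\le\tau\le\tau_1$ and for every $r_0$. Letting $r_0\to0$ gives $h(T-\tau_1,0)=0$, which contradicts Definition \ref{def}.\qed

\section*{Appendix: the self-similar profile}

We use the following classical facts about the equation $\partial_\tau u=c\,\partial_x^2u^m$ on $\RR$, with $m>1$ and $c>0$; see \cite{BCP,DK,Vaz}. For every continuous $u_0\ge0$ with $u_0(x)=o(|x|^{2/(m-1)})$ at infinity, there is a unique continuous nonnegative global solution with initial value $u_0$. Such solutions obey the comparison principle. They are smooth wherever they are positive, and this holds up to $\tau=0$ near the points where $u_0$ is smooth and positive. For \eqref{pme} we have $m=2+\alpha$.

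\setcounter{Theo}{0}
\renewcommand{\theTheo}{A.\arabic{Theo}}
\begin{lemm}\label{lemProfile}
Let $1<q<\frac2{1+\alpha}$ and $a=1/(2-(1+\alpha)q)$. The solution $\bar H$ of \eqref{pme} with initial value $|x|^q$ is even in $x$, and it is positive and smooth on $([0,\infty[\times\RR)\setminus\{(0,0)\}$. It satisfies $\bar H(\tau,0)=\tau^{aq}\bar H(1,0)$ and, with $\bar R=\tau^a+|x|$,
$$
\bar H\approx\bar R^q,\qquad|\partial_x^k\bar H|\lesssim_k\bar R^{q-k},\qquad|\partial_\tau\bar H|\lesssim\bar R^{q-1/a}.
$$
\end{lemm}

\begin{proof}
By uniqueness, $\bar H$ is even and
$$
\bar H(\lambda^{1/a}\tau,\lambda x)=\lambda^q\bar H(\tau,x)\qquad\hbox{for all }\lambda>0 .
$$
For $x_0\ne0$ we can place below $|x|^q$ a time translate of a small Barenblatt solution centred at $x_0$. This solution stays positive at $x_0$, and its support eventually contains the origin in its interior. Hence $\bar H(\tau,x_0)>0$ for all $\tau\ge0$, and $\bar H(\tau,0)>0$ for large $\tau$. By scaling, $\bar H(\tau,0)>0$ for every $\tau>0$. Thus $\bar H$ is positive, and therefore smooth, away from $(0,0)$. The stated bounds hold on the compact set $\{\bar R=1\}$, and they extend to all $(\tau,x)$ by homogeneity.
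\end{proof}

\end{document}
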